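\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref,cleveref,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qtns}[thm]{Questions}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\Zh}{\widehat{\Z}^p}
\newcommand{\Af}{\mathbb{A}_f^p}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}

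\title[Siegel modular varieties in positive characteristic]{Rigidity of Siegel modular varieties and their ordinary loci in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\calA_{g,N}$ be the Siegel modular variety of genus $g\ge 2$ and level $N\ge3$ over an algebraically closed field of characteristic $p\nmid N$. We prove that an abelian scheme with level structure over the ordinary locus of $\calA_{g,N}$ is, on a finite cover, isogenous to a power of the universal family times a constant. We deduce that every dominant morphism $\calA_{g,N}\to\calA_{g,M}$ is a power of Frobenius followed by a Hecke map. In particular, for every $p$, both $\calA_{g,N}$ and its ordinary locus have automorphism group $\Sp_{2g}(\Z/N)/\{\pm1\}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

Let $k$ be an algebraically closed field of characteristic $p>0$. For $N\ge3$ prime to $p$, let $\calA_{g,N}$ be the moduli space over $k$ of $g$-dimensional principally polarized abelian varieties with symplectic level $N$ structure, and let $\calA_{g,N}^{\ord}$ be its ordinary locus. Morphisms are over $k$, and $M$ will always denote a second integer that is at least $3$ and prime to $p$. Can a Siegel modular variety acquire new symmetries when it is reduced modulo $p$? We show that for $g\ge2$ it cannot, even after the non-ordinary divisor is removed.

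\begin{thm}\label{thm:aut}
For every $g\ge2$ and every $p\nmid N$,
\[
\Aut(\calA_{g,N})=\Aut(\calA_{g,N}^{\ord})=\Sp_{2g}(\Z/N)/\{\pm1\}.
\]
\end{thm}

Modular curves do acquire new symmetries. The best known example is Adler's action of the Mathieu group $M_{11}$ on $X(11)$ in characteristic $3$ \cite{Adler}; see \cite{BCG,KR} for further work on automorphisms of modular and Shimura curves. Local and infinitesimal rigidity of morphisms to Siegel varieties in characteristic $p$ is studied in \cite{Pos}. We know of no earlier determination of the groups in \Cref{thm:aut}.

\Cref{thm:aut} follows from a classification of morphisms. In \Cref{ssec:Hecke} we recall the morphisms $T_{r,\gamma}:\calA_{g,N}\to\calA_{g,M}$ that replace $A$ by its Frobenius twist $A^{(p^r)}$ and then apply a prime-to-$p$ Hecke operator $\gamma$.

\begin{thm}\label{thm:maps}
Let $g\ge2$.
\begin{enumerate}
\item Let $f:\calA_{g,N}^{\ord}\to\calA_{h,M}$ be a morphism with $h\le g$ whose image is not contained in one isogeny class. Then $h=g$ and $f$ is the restriction of some $T_{r,\gamma}$.
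\item Let $g\ge3$, and let $f$ be an endomorphism of the moduli stack $\calA_g$ whose image is not contained in one isogeny class. Then there is an $r\ge0$ such that $f(A,\lambda)\cong(A,\lambda)^{(p^r)}$ for all $(A,\lambda)\in\calA_g(k)$.
\end{enumerate}
\end{thm}

The maps $T_{0,\gamma}$ are defined over the Witt vectors, and $T_{r,\gamma}$ has zero differential when $r>0$. Thus every separable dominant morphism $\calA_{g,N}\to\calA_{g,M}$ lifts to characteristic zero.

Over $\C$ one computes $\Aut(\calA_{g,N})$ by lifting automorphisms to Siegel space. There is no such uniformization over $k$, and there is no a priori reason for an automorphism to lift to characteristic zero. The ordinary locus poses a second problem, since an automorphism of it might exchange the non-ordinary divisor with a divisor at infinity. We handle both problems by studying the pullback of the universal abelian scheme $\calX$. The key result is the following form of superrigidity.

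\begin{thm}\label{thm:super}
Let $g\ge2$, and let $\calB$ be an abelian scheme over $\calA_{g,N}^{\ord}$ such that $\calB[M]$ is constant. Then there are a connected finite \'etale cover $Y'\to\calA_{g,N}$, an integer $m\ge0$ and an abelian variety $B$ over $k$ such that $\calB$ is isogenous to $\calX^m\times B$ over the ordinary locus of $Y'$.

If $g\ge3$ and $\calB$ is an abelian scheme over all of $\calA_{g,N}$, the same conclusion holds with no assumption on $\calB[M]$.
\end{thm}

The proof first shows that $\calB$ has no monodromy around the non-ordinary divisor, because that divisor stays irreducible in every tame cover. This kind of argument is due to Abhyankar \cite{Abh}; see also Nori \cite{Nori}. Over $\C$, connectedness of the preimage of a divisor is used in \cite{BFJS} to extend automorphisms across it. We then identify the monodromy of $\calB$ using the superrigidity of $\Sp_{2g}(\Z)$ and the slopes of Frobenius, and recover $\calB$ from its monodromy using the isogeny theorem of Tate, Zarhin and Mori. Classifying the monodromy and then recovering the family is also the plan of Farb's theorem on the complex period map \cite{Farb}.

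\begin{rem}
\Cref{thm:aut} fails for $g=1$, even without compactifying. The curve $\calA_{1,4}$ is $\bbP^1\ssm\{0,\infty,\pm1,\pm i\}$. In characteristic $5$ this is $\bbP^1\ssm\bbP^1(\F_5)$, whose automorphism group $\PGL_2(\F_5)$ has order $120$ rather than $24$.
\end{rem}

\begin{rem}
In \Cref{thm:maps}(1) it is not enough to assume that $f$ is nonconstant. The ordinary locus has nonconstant regular functions, and for odd $p$ these can be composed with the maps from $\bbP^1$ to the supersingular locus constructed by Moret-Bailly \cite{MB}.
\end{rem}

\noindent\textbf{Further questions.} Our proof uses higher rank, and it uses tameness along the non-ordinary divisor. It therefore says nothing about the following.

\begin{qtns}{\ }
\begin{enumerate}
\item Does every automorphism of a good reduction of an arithmetic ball quotient of dimension at least two lift to characteristic zero?
\item Does \Cref{thm:aut} have an analogue for Igusa varieties?
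\end{enumerate}
\end{qtns}

\subsubsection*{Organization of the paper}
\Cref{sec:Prelims} fixes notation and states the results we quote. \Cref{sec:More} treats covers and isogenies. We prove \Cref{thm:super} in \Cref{sec:Super}, and \Cref{thm:maps,thm:aut} in \Cref{sec:Main}.

\section{The ordinary locus as a divisor complement}\label{sec:Prelims}

From now on $g\ge2$. We write
\[
Y=\calA_{g,N},\qquad U=\calA_{g,N}^{\ord},\qquad D=Y\ssm U,\qquad d=\dim Y=g(g+1)/2.
\]
Let $K=k(Y)$, let $K^s$ be a separable closure, and let $X$ be the generic fiber of $\calX$. The letter $\ell$ denotes a prime different from $p$.

\subsection{Siegel modular varieties}\label{ssec:Siegel}

Let $\Zh=\prod_{\ell\ne p}\Z_\ell$ and $\Af=\Zh\otimes\Q$. We fix a compatible system of roots of unity in $k$, so that Weil pairings on the Tate modules $T^pA=\prod_{\ell\ne p}T_\ell A$ take values in $\Zh$. Let $\Gamma(N)<\Sp_{2g}(\Z)$ and $C_N<\Sp_{2g}(\Zh)$ be the principal congruence subgroups of level $N$.

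The following facts are in Faltings--Chai \cite[Ch.\ IV, V]{FC}. The variety $Y$ is the special fiber of a smooth scheme $\calY$ over the Witt ring $W(k)$ with geometrically irreducible fibers. The Kodaira--Spencer map $\mathrm{Sym}^2\,\mathbb{E}\to\Omega^1_Y$ is an isomorphism, where $\mathbb{E}$ is the Hodge bundle. The scheme $\calY$ has a smooth projective toroidal compactification whose boundary is a relative normal crossings divisor. It also has a projective minimal compactification $\calY^*$. A power of $\omega=\det\mathbb{E}$ extends to a very ample line bundle on $\calY^*$, and the boundary has codimension $g$ in each fiber. Let $Y^*$ be the normalization of the reduced special fiber of $\calY^*$.

Since $\calA_{g,n}$ is irreducible for all $n$ prime to $p$, the group $\Gal(K^s/K)$ acts on $T^pX$ with image $C_N$. It follows that $\End(X_{K^s})=\Z$. We also need the monodromy at $p$.

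\begin{thm}[{\cite[\S V.7]{FC}; see also \cite{CO}}]\label{thm:Igusa}
The action of $\Gal(K^s/K)$ on the \'etale quotient of $X[p]$ has image $\GL_g(\F_p)$.
\end{thm}

Let $\pi_1^t(Y)$ be the quotient of $\pi_1(Y)$ classifying covers that are tame along the toroidal boundary. Grothendieck's specialization theorem \cite[Exp.\ XIII]{SGA1}, \cite[App.\ A]{LO} gives a homomorphism
\begin{equation}\label{eq:sp}
\Gamma(N)\longrightarrow\pi_1^t(Y)
\end{equation}
with dense image. It pulls $T_\ell X$ back to the standard representation.

\subsection{The Hasse divisor}\label{ssec:Hasse}

The divisor $D$ is the zero set of the Hasse invariant, a section of $\omega^{p-1}$. Since $Y^*$ is normal and its boundary has codimension at least two, a power of this section extends to a section of a very ample line bundle on $Y^*$. Its zero set $D^*$ is therefore a hyperplane section in some projective embedding of $Y^*$. The following is well known.

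\begin{prop}\label{prop:smooth}
There is a closed subset $Z\subset D^*$ with $\dim Z\le d-3$ such that $D^*\ssm Z$ is a smooth divisor in $Y\ssm Z$.
\end{prop}
\begin{proof}
Let $Z$ consist of the boundary points of $D^*$ and the points of $D$ with $a$-number at least two. The second set has codimension three \cite{vdG}. The first has codimension at least $g$. If $g=2$ it is finite, because the general point of a boundary curve corresponds to an extension of an ordinary elliptic curve by a torus, where the Hasse invariant is nonzero.

The Hasse invariant is the determinant of $\mathbb{E}\to H^1_{\mathrm{dR}}/\mathbb{E}'$, where $\mathbb{E}'$ is the conjugate subbundle. Both $\mathbb{E}$ and $\mathbb{E}'$ are Lagrangian, and $\mathbb{E}'$ is horizontal. At a point with $a$-number one they meet in a line $ke$. The derivative of the determinant along a tangent vector $\xi$ is then a fixed nonzero multiple of $\langle\nabla_\xi e,e\rangle$. This linear form in $\xi$ is the Kodaira--Spencer image of $e^2$, so it is nonzero.
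\end{proof}

\subsection{Frobenius and Hecke maps}\label{ssec:Hecke}

For an abelian scheme $A$ over a $k$-scheme, let $F^r:A\to A^{(p^r)}$ be the iterated relative Frobenius. A polarization $\lambda$ satisfies $(F^r)^*\lambda^{(p^r)}=p^r\lambda$. Let $\nu$ be the multiplier character of $\GSp_{2g}$. Suppose that $r\ge0$ and $\gamma\in\GSp_{2g}(\Af)$ satisfy
\begin{equation}\label{eq:adm}
\nu(\gamma)^{-1}=p^rn\quad\text{for a positive } n\in\Z_{(p)}^\times,
\qquad\qquad \gamma^{-1}C_N\gamma\subset\pm C_M .
\end{equation}
Given a point $(A,\lambda,\alpha)$ of $Y$, lift the level structure $\alpha$, pro-\'etale locally, to a symplectic isomorphism $\eta:(\Zh)^{2g}\to T^pA$. Up to isomorphism there is a unique prime-to-$p$ quasi-isogeny $\psi:A^{(p^r)}\to A'$ such that $\eta'=\psi F^r\eta\gamma$ maps $(\Zh)^{2g}$ onto $T^pA'$. Define $\lambda'$ by $\psi^*\lambda'=n\lambda^{(p^r)}$.

By the first condition in \eqref{eq:adm}, $\lambda'$ is a principal polarization and $\eta'$ is symplectic. By the second, the isomorphism class of $(A',\lambda',\eta'\bmod M)$ does not depend on $\eta$. This defines
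\[
T_{r,\gamma}:\calA_{g,N}\longrightarrow\calA_{g,M}.
\]
Multiplying $\gamma$ by a scalar in $\Z_{(p)}^\times$ does not change $T_{r,\gamma}$. A Frobenius twist has zero Kodaira--Spencer map, so $T_{r,\gamma}$ has zero differential when $r>0$.

\subsection{Three general theorems}

\begin{thm}[Connectedness {\cite[Thm.\ 2.1]{FL}}]\label{thm:conn}
Let $P$ be an irreducible projective variety over $k$ and $\pi:P\to\bbP^n$ a finite morphism. The preimage of any linear subspace of codimension less than $\dim P$ is connected.
\end{thm}

\begin{thm}[Superrigidity {\cite[\S16]{BMS}, \cite[Ch.\ VIII]{Mar}}]\label{thm:Margulis}
For $g\ge2$, every finite-dimensional complex representation of $\Gamma(N)$ agrees on a subgroup of finite index with an algebraic representation of $\Sp_{2g}$.
\end{thm}

\begin{thm}[Tate, Zarhin, Mori; see \cite{Zar}]\label{thm:Tate}
Let $A_1,A_2$ be abelian varieties over a finitely generated field $K_0$ of characteristic $p$, with absolute Galois group $G_0$. The rational Tate modules $V_\ell A_i$ are semisimple representations of $G_0$, and
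\[
\Hom_{K_0}(A_1,A_2)\otimes\Q_\ell=\Hom_{G_0}(V_\ell A_1,V_\ell A_2).
\]
\end{thm}

An abelian variety over $K$ descends to $k_0(Y)$ for some finitely generated $k_0\subset k$. The image of $\Gal(K^s/K)$ is normal in the absolute Galois group of $k_0(Y)$. By Clifford's theorem, rational Tate modules are therefore also semisimple over $K$.

\section{Some properties of covers and isogenies}\label{sec:More}

\subsection{The Hasse divisor stays irreducible}

\begin{prop}\label{prop:normal}
Let $U'\to U$ be a connected finite \'etale Galois cover with group $G$ that is tame along $D$, and let $\pi:P\to Y^*$ be the normalization of $Y^*$ in $k(U')$. Then $\pi^{-1}(D^*)$ is irreducible. In particular $D$ is irreducible, and its inertia group is normal in $G$.
\end{prop}
\begin{proof}
Give $D'=\pi^{-1}(D^*)$ its reduced structure, and let $Z$ be as in \Cref{prop:smooth}. By Abhyankar's lemma \cite[Exp.\ XIII, \S5]{SGA1}, \'etale locally near a point of $D^*\ssm Z$ the map $\pi$ is a disjoint union of covers $t^e=s$, where $s$ is a local equation of the smooth divisor $D$. Thus $D'$ is smooth outside $\pi^{-1}(Z)$, and distinct components of $D'$ can meet only in $\pi^{-1}(Z)$.

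Embed $Y^*$ so that $D^*$ is a hyperplane section, and choose a linear subspace $L$ of codimension $d-2$ that misses $Z$. The set $\pi^{-1}(L\cap D^*)$ is connected by \Cref{thm:conn}. It meets every component of $D'$, since each has dimension $d-1$. It also misses $\pi^{-1}(Z)$. Hence $D'$ has only one component. The decomposition group of that component is all of $G$, and an inertia group is normal in its decomposition group.
\end{proof}

\subsection{The full fundamental group}

The next proposition is a standard Lefschetz argument. It is used only for the statements that assume $g\ge3$.

\begin{prop}\label{prop:Lefschetz}
For $g\ge3$ there is a homomorphism $\Gamma(N)\to\pi_1(Y)$ with dense image that pulls $T_\ell X$ back to the standard representation.
\end{prop}
\begin{proof}
Embed $\calY^*$ in a projective space over $W(k)$. The boundary has codimension at least three. A general linear subspace of codimension $d-2$ over $k$ therefore misses it and cuts $Y$ transversally in a smooth projective surface $\Sigma$. Lifting the subspace gives a smooth projective surface over $W(k)$ inside $\calY$.

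Over $\C$, a general such section has fundamental group mapping isomorphically to $\Gamma(N)$, by the Lefschetz theorem for smooth quasiprojective varieties \cite[Part II, \S1.2]{GM}. The transverse sections missing the boundary form a smooth proper family over a connected base. Hence the geometric generic fiber of our lift has as fundamental group the profinite completion of $\Gamma(N)$. This group surjects onto $\pi_1(\Sigma)$ by specialization \cite[Exp.\ X]{SGA1}, compatibly with the Tate module of $\calX$.

Finally, $\pi_1(\Sigma)\to\pi_1(Y)$ is surjective. Indeed, given a connected finite \'etale cover of $Y$, apply \Cref{thm:conn} to the normalization of $Y^*$ in that cover. It shows that the preimage of $\Sigma$ is connected.
\end{proof}

\subsection{Subgroups of the generic abelian variety}

\begin{prop}\label{prop:subgroups}
Let $H\subset X$ be a finite subgroup scheme over $K$ of $p$-power order that does not contain $X[p]$. Then $H=\ker F^r$ for some $r\ge0$.
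\end{prop}
\begin{proof}
Let $r$ be maximal with $\ker F^r\subset H$. Put $A=X^{(p^r)}$ and $\overline H=H/\ker F^r\subset A$. Since $A$ is ordinary, there is an exact sequence
\[
0\longrightarrow\ker F_A\longrightarrow A[p]\longrightarrow A[p]^{\mathrm{\acute et}}\longrightarrow0 .
\]
The outer terms are Cartier dual to each other, so both are simple over $K$ by \Cref{thm:Igusa}. Maximality of $r$ gives $\overline H\cap\ker F_A=0$, so $\overline H$ is \'etale.

Suppose that $\overline H\neq0$. Then $E=\overline H[p]$ maps isomorphically onto $A[p]^{\mathrm{\acute et}}$. An \'etale subgroup is determined by its geometric points, so $E$ is the only \'etale subgroup of $A[p]$ of order $p^g$.

If $r\ge1$, then $E$ must be the kernel of the Verschiebung $A\to X^{(p^{r-1})}$. Thus $H$ contains $\ker(pF^{r-1})\supset X[p]$, contrary to assumption.

If $r=0$, then $X[p]/E$ is the Frobenius kernel of $X/E$, so $X\cong X/X[p]\cong(X/E)^{(p)}$. The Kodaira--Spencer map of $X$ then vanishes, which is false. Hence $\overline H=0$.
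\end{proof}

\section{The proof of \Cref{thm:super}}\label{sec:Super}

Fix $\ell$, put $V=V_\ell X$, and let $\rho:\pi_1(U)\to\GL(T_\ell\calB)$ be the monodromy representation. The proof has four steps.

\medskip
\noindent\textbf{Step 1.} If $\calB[M]$ is constant, then $\rho$ factors through $\pi_1^t(Y)$.

\smallskip
\noindent\textbf{Proof.} Since $M\ge3$, Raynaud's criterion \cite[Exp.\ IX, Prop.\ 4.7]{SGA7} shows that $\calB_K$ has semistable reduction at every divisorial valuation of $K$. Each inertia group therefore acts unipotently on $T_\ell\calB$. Its image is a pro-$\ell$ group, so $\rho$ is tame along $D$ and along the toroidal boundary.

Let $I$ be an inertia group of $D$. Applying \Cref{prop:normal} to the reductions of $\rho$ modulo powers of $\ell$ shows that the closed subgroup $\rho(I)$ is normal in the image of $\rho$. Since $V_\ell\calB$ is semisimple, its restriction to $\rho(I)$ is semisimple. That restriction is also unipotent, so $\rho(I)=1$. By purity of the branch locus $\rho$ factors through $\pi_1(Y)$, and hence through $\pi_1^t(Y)$.

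\medskip
For a partition $\mu=(\mu_1\ge\dots\ge\mu_g\ge0)$, let $V_\mu\subset V^{\otimes|\mu|}$ be a copy of the irreducible representation of $\Sp(V)$ with highest weight $\mu$. It is stable under $\GSp(V)$.

\medskip
\noindent\textbf{Step 2.} There is a connected finite \'etale cover $Y'\to Y$ for which evaluation gives an isomorphism
\begin{equation}\label{eq:decomp}
\bigoplus_\mu V_\mu\otimes W_\mu\overset{\sim}{\longrightarrow}V_\ell\calB,
\qquad W_\mu=\Hom_{\pi_1(Y')}(V_\mu,V_\ell\calB).
\end{equation}

\smallskip
\noindent\textbf{Proof.} Pull $\rho$ back to $\Gamma(N)$. Under the first hypothesis of the theorem we use Step 1 and \eqref{eq:sp}, and under the second we use \Cref{prop:Lefschetz}. Choose an embedding $\Q_\ell\hookrightarrow\C$. By \Cref{thm:Margulis}, the representation is algebraic on a finite index subgroup $\Gamma'$.

The group $\Gamma'$ is Zariski dense in $\Sp_{2g}$, so the $V_\mu$ restrict to pairwise nonisomorphic absolutely irreducible representations of it. This proves \eqref{eq:decomp} with $\Gamma'$ in place of $\pi_1(Y')$, first over $\C$ and hence over $\Q_\ell$. The closure of the image of $\Gamma'$ in $\pi_1^t(Y)$, or in $\pi_1(Y)$, is open. Let $Y'$ be the corresponding cover. The claim follows by continuity.

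\medskip
Choose a finitely generated field $k_0\subset k$ over which $Y'$, $\calX$ and $\calB$ are defined. Let $G_0$ be the absolute Galois group of $K_0=k_0(Y')$. It acts on $V$ through $\GSp(V)$, and it normalizes the geometric monodromy. Thus $G_0$ acts on each $W_\mu$ through the absolute Galois group of $k_0$, and \eqref{eq:decomp} is $G_0$-equivariant. Write $W=W_{(1,0,\dots,0)}$.

\medskip
\noindent\textbf{Step 3.} We have $W_\mu=0$ for $|\mu|\ge2$, and $G_0$ acts on $W$ through a finite group.

\smallskip
\noindent\textbf{Proof.} Choose a normal integral scheme $S$ of finite type over $\F_p$, with function field $K_0$, over which both abelian varieties extend to abelian schemes and $\calX$ is ordinary. Consider the Frobenius element at a closed point of $S$ with residue field $\F_q$. Its eigenvalues on $V$ and on $V_\ell\calB$ are Weil $q$-numbers. By \eqref{eq:decomp}, each eigenvalue $w$ on $W_\mu$ is an algebraic number.

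Let $v$ be any $p$-adic valuation of $\overline\Q$, normalized by $v(q)=1$. Since $\calX$ is ordinary, we can write the eigenvalues on $V$ as $a_1,\dots,a_g,q/a_1,\dots,q/a_g$ with $v(a_i)=0$. The extreme weights of $V_\mu$ show that
\[
w\prod_i a_i^{\mu_i}\qquad\text{and}\qquad w\prod_i(q/a_i)^{\mu_i}
\]
are eigenvalues on $V_\ell\calB$. Weil $q$-numbers have valuation in $[0,1]$, so
\[
0\le v(w)\le 1-|\mu| .
\]
This proves the first assertion.

Now let $|\mu|=1$. Then $v(w)=0$ for every $v$ above $p$. As a quotient of two Weil $q$-numbers, $w$ is a unit at all other finite places and has absolute value one at all infinite places. By Kronecker's theorem it is a root of unity.

Only finitely many roots of unity have degree at most $\dim W$ over $\Q_\ell$. Hence there is an $e\ge1$ such that every Frobenius element $\sigma$ satisfies $(\sigma^e-1)^{\dim W}=0$ on $W$. By the Chebotarev density theorem the same holds for every $\sigma\in G_0$. Fix a $G_0$-stable lattice in $W$, and let $G_1$ be the open normal subgroup acting trivially on it modulo $\ell^2$. The eigenvalues of an element of $G_1$ are roots of unity congruent to $1$ modulo $\ell^2$, so $G_1$ acts unipotently. But $W\subset V^\vee\otimes V_\ell\calB$ is semisimple by \Cref{thm:Tate}, since tensor products of semisimple representations in characteristic zero are semisimple. Thus $G_1$ acts trivially.

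\medskip
\noindent\textbf{Step 4.} Over $K'=k(Y')$, the abelian variety $\calB_{K'}$ is isogenous to $X^m\times B$, with $B$ defined over $k$.

\smallskip
\noindent\textbf{Proof.} By Step 3 we may enlarge $k_0$ so that $G_0$ acts trivially on $W$. Then \Cref{thm:Tate} gives $W=\Hom_{K_0}(X,\calB)\otimes\Q_\ell$. With $m=\dim W$, we obtain a homomorphism $X^m\to\calB_{K'}$ that maps $V^m$ isomorphically onto $V\otimes W$. Its kernel is finite, so $\calB_{K'}$ is isogenous to $X^m\times B'$ for some $B'$ over $K'$. By \eqref{eq:decomp} and Step 3, the Galois group of $K'$ acts trivially on $V_\ell B'$.

Let $B$ be the $K'/k$-trace of $B'$. The canonical map $\tau:B_{K'}\to B'$ has finite kernel, and $B'(K')/\tau B(k)$ is finitely generated by the Lang--N\'eron theorem; see \cite{Con} for both facts. The divisible group $B'[\ell^\infty]\subset B'(K')$ has trivial image in this quotient. It is Zariski dense in $B'$, so $\tau$ is surjective and hence an isogeny.

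\medskip
\noindent\textbf{Completing the proof of \Cref{thm:super}.} A homomorphism between the generic fibers of abelian schemes over a normal base extends over the base \cite[Prop.\ I.2.7]{FC}. Apply this to the isogeny of Step 4 and to an integer multiple of its inverse. \qed

\section{Proofs of \Cref{thm:maps,thm:aut}}\label{sec:Main}

\begin{proof}[Proof of \Cref{thm:maps}]
Let $(\calB,\lambda')$ be the principally polarized abelian scheme defined by $f$. It lives over $U$ in case (1), and in case (2) we pull it back to $Y$ for some level $N$. Apply \Cref{thm:super}. If $m=0$, all closed fibers of $\calB$ are isogenous to $B$, which is excluded. Comparing dimensions, $\calB$ has relative dimension $g$ and $\calB_{K'}$ is isogenous to $X_{K'}$.

Since $\End(X_{K^s})=\Z$, the group $\Hom(X_{K^s},\calB_{K^s})$ is infinite cyclic. Let $\varphi$ be a generator. The group $\Gal(K^s/K)$ acts on it by a character $\chi$ with values in $\{\pm1\}$, which is trivial over $K'$. In particular $\ker\varphi$ is defined over $K$. As $\varphi$ is a generator, its kernel contains no $X[n]$ with $n>1$. \Cref{prop:subgroups}, applied to the $p$-primary part of the kernel, gives
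\[
\varphi=\psi\circ F^r,
\]
where $\psi$ is an isogeny of degree prime to $p$. Using $\End(X_{K^s})=\Z$ again, we have $\psi^*\lambda'=n\lambda^{(p^r)}$ for a positive integer $n$ prime to $p$.

In case (1), lift the two level structures to symplectic isomorphisms $\eta:(\Zh)^{2g}\to T^pX$ and $\eta':(\Zh)^{2g}\to T^p\calB$. Define $\gamma\in\GL_{2g}(\Af)$ by $\eta'=\varphi\eta\gamma$. Since $\varphi^*\lambda'=p^rn\lambda$, the matrix $\gamma$ is a symplectic similitude with $\nu(\gamma)^{-1}=p^rn$. For $\sigma\in\Gal(K^s/K)$ write $\sigma\eta=\eta u_\sigma$ and $\sigma\eta'=\eta'u'_\sigma$. Then
\[
\chi(\sigma)\,\gamma^{-1}u_\sigma\gamma=u'_\sigma\in C_M,
\]
and $u_\sigma$ ranges over all of $C_N$. Thus $(r,\gamma)$ satisfies \eqref{eq:adm}. By construction $f$ and $T_{r,\gamma}$ agree at the geometric generic point of $U$, so they agree on $U$.

In case (2), the degree of $\varphi$ depends only on $f$ and a geometric generic point of $\calA_g$, so it is independent of $N$. Given $\ell\ne p$, take $N$ prime to $\ell$. Then $\ker\varphi\cap X[\ell]$ is a proper subgroup of $X[\ell]$ stable under $\Sp_{2g}(\F_\ell)$, and hence is zero. Therefore $\psi$ is an isomorphism and $n=1$. This isomorphism is defined over $K'$, so it extends over $Y'$ by \cite[Prop.\ I.2.7]{FC}. Every $k$-point of $\calA_g$ lifts to $Y'$, which finishes the proof.
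\end{proof}

\begin{proof}[Proof of \Cref{thm:aut}]
An automorphism $f$ of $Y$ or of $U$ gives a dominant morphism $U\to Y$. Its image is not contained in one isogeny class: it contains ordinary points defined over $\overline\F_p$, and each ordinary isogeny class over $\overline\F_p$ is countable, so this is clear when $k$ is uncountable. We may assume that $k$ is uncountable, since the conclusion can be checked after extending $k$. By \Cref{thm:maps}(1) with $M=N$, we have $f=T_{r,\gamma}$. The differential of $f$ is nonzero, so $r=0$.

For $x\in\Z^{2g}$ let $\tau_x$ be the endomorphism $z\mapsto\langle x,z\rangle x$. The transvection $t=1+N\tau_x$ lies in $C_N$, so $\gamma^{-1}t\gamma\in\pm C_N$. If the sign were negative, then $N^{2g}$ would divide $\det(1+t)=2^{2g}$, which is impossible for $N\ge3$. Hence $\gamma^{-1}\tau_x\gamma$ has entries in $\Zh$.

When $\langle x,y\rangle=1$, the product $\tau_x\tau_y$ is the map $z\mapsto\langle y,z\rangle x$. These maps span the full matrix ring $\mathrm{M}_{2g}(\Z)$. The lattice $\gamma(\Zh)^{2g}$ is therefore stable under this ring, so it equals $c(\Zh)^{2g}$ for a positive $c\in\Z_{(p)}^\times$. After dividing $\gamma$ by $c$, we have $\gamma\in\GSp_{2g}(\Zh)$. Its multiplier is then a positive rational number that is a unit at every prime, so $\gamma\in\Sp_{2g}(\Zh)$. Thus
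\[
f(A,\lambda,\alpha)=(A,\lambda,\alpha\gamma).
\]
Conversely, this formula defines an action of $\Sp_{2g}(\Z/N)$ on $Y$ that preserves $U$. Its kernel is $\{\pm1\}$, because $\Aut(X_{K^s})=\{\pm1\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abh} S.~Abhyankar, Tame coverings and fundamental groups of algebraic varieties, I, \emph{Amer. J. Math.} 81 (1959).

\bibitem{Adler} A.~Adler, The Mathieu group $M_{11}$ and the modular curve $X(11)$, \emph{Proc. London Math. Soc.} 74 (1997).

\bibitem{BFJS} G.~Baldi, B.~Farb, A.~Javanpeykar and M.~Stover, Automorphisms of the moduli space of smooth cubic surfaces and its fundamental group, arXiv:2605.16658.

\bibitem{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, Solution of the congruence subgroup problem for $\mathrm{SL}_n$ ($n\ge3$) and $\Sp_{2n}$ ($n\ge2$), \emph{Publ. Math. IH\'ES} 33 (1967).

\bibitem{BCG} P.~Bending, A.~Camina and R.~Guralnick, Automorphisms of the modular curve, in \emph{Progress in Galois theory}, Springer, 2005.

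\bibitem{CO} C.-L.~Chai and F.~Oort, Monodromy and irreducibility of leaves, \emph{Ann. of Math.} 173 (2011).

\bibitem{Con} B.~Conrad, Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem, \emph{Enseign. Math.} 52 (2006).

\bibitem{FC} G.~Faltings and C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem{Farb} B.~Farb, Global rigidity of the period mapping, preprint, 2021.

\bibitem{FL} W.~Fulton and R.~Lazarsfeld, Connectivity and its applications in algebraic geometry, in \emph{Algebraic geometry}, Lecture Notes in Math. 862, Springer, 1981.

\bibitem{vdG} G.~van der Geer, Cycles on the moduli space of abelian varieties, in \emph{Moduli of curves and abelian varieties}, Vieweg, 1999.

\bibitem{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. 224, Springer, 1971.

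\bibitem{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique} (SGA 7 I), Lecture Notes in Math. 288, Springer, 1972.

\bibitem{KR} A.~Kontogeorgis and V.~Rotger, On the non-existence of exceptional automorphisms on Shimura curves, arXiv:0804.4276.

\bibitem{LO} M.~Lieblich and M.~Olsson, Generators and relations for the \'etale fundamental group, \emph{Pure Appl. Math. Q.} 6 (2010).

\bibitem{Mar} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MB} L.~Moret-Bailly, Familles de courbes et de vari\'et\'es ab\'eliennes sur $\bbP^1$, \emph{Ast\'erisque} 86 (1981).

\bibitem{Nori} M.~V.~Nori, Zariski's conjecture and related problems, \emph{Ann. Sci. \'Ecole Norm. Sup.} 16 (1983).

\bibitem{Pos} \emph{Positivity of Hodge bundles and rigidity of modular morphisms in positive characteristic}, preprint, arXiv:2612.10067.

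\bibitem{Zar} Yu.~G.~Zarhin, Abelian varieties over fields of finite characteristic, \emph{Cent. Eur. J. Math.} 12 (2014).

\end{thebibliography}

\end{document}
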